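\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Theorem}{Theorem}
\renewcommand{\theTheorem}{\Alph{Theorem}}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\bQ}{{\mathbf Q}}
\newcommand{\bZ}{{\mathbf Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\wt}[1]{{\widetilde{#1}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\SL}{SL}

\begin{document}
\title[Prosoluble Galois groups]{On the inverse Galois problem for
prosoluble groups with dense torsion}
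\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a number field and let $G$ be a countably based prosoluble
group in which the elements of finite order are dense. We show that
$G$ is the Galois group of a tame extension of $F$ all of whose
decomposition groups are finite and cyclic. In particular, every
countably based prosoluble group of finite exponent is a Galois group
over $F$; Neukirch proved this when the exponent is prime to the
number of roots of unity in $F$. The proof combines a recent theorem
of Demeio with a calculation of the Brauer--Manin obstruction for
embedding problems arising from free products of cyclic groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a number field. A theorem of Shafarevich (see \cite{Sh} and
\cite[IX.6]{NSW}) asserts that every finite soluble group is a Galois
group over $F$, and it is natural to ask which \textit{infinite}
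prosoluble groups $G$ have the same property. Such a group must be
countably based, but this is not enough: $\bZ_p \times \bZ_p$ is not a
Galois group over $\bQ$. The difficulty is that the finite quotients
of $G$ have to be realised compatibly, so that a field chosen at one
stage must survive infinitely many further embedding problems.

Neukirch overcame this difficulty for groups of finite exponent prime
to the number of roots of unity in $F$ (see \cite{Neu} and
\cite[Theorem 9.5.5]{NSW}, and also \cite[Theorem 2.1.11]{Se}). More
recently, Hajir, Larsen, Maire and Ramakrishna have realised a large
class of finitely generated pro-$p$ groups, again assuming that $\mu_p
\not\subseteq F$ (see \cite{HLMR}). These results say nothing about
groups of even order. Shafarevich's method does apply at the prime
$2$, but it discards part of the field already constructed at each
step, and so it does not directly pass to a limit. It was used by
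Checcoli and Fehm to realise direct products of finite soluble groups
by extensions of $\bQ$ with finite local degrees (see \cite{CF}). As
far as we know, it has remained open whether Neukirch's theorem holds
for even exponent, even for pro-$2$ groups over $\bQ$.

In this paper we shall remove the hypothesis on roots of unity, and
considerably weaken the hypothesis on the exponent. Say that a
profinite group \textit{has dense torsion} if its elements of finite
order form a dense subset. Our main result is as follows (see Theorem
\ref{T:main} below).

\begin{Theorem} \label{T:A}
Let $G$ be a countably based prosoluble group with dense torsion. Then
there is a tamely ramified Galois extension of $F$ with group $G$ all
of whose decomposition groups are finite and cyclic.

Suppose further that $\Sigma$ is a finite set of places of $F$, and
that an element $g_v \in G$ of finite order is given for each $v \in
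\Sigma$, with $g_v = 1$ if $v \mid 2\infty$. Then we may arrange that
each $v \in \Sigma$ is unramified, with Frobenius element conjugate to
$g_v$.
\end{Theorem}

The order of $G$ may be divisible by infinitely many primes here. The
theorem applies to every countably based prosoluble completion of a
torsion group. It shows, for instance, that the pro-$2$ completion of
Grigorchuk's group \cite{Gr} is the Galois group of a totally real,
tame extension of $\bQ$.

Checcoli has shown that a Galois extension of $F$ has uniformly
bounded local degrees if and only if its group has finite exponent
(see \cite{Ch}). If we merely ask for the local degrees to be finite,
then the hypothesis of Theorem \ref{T:A} turns out to be exactly the
right one.

\begin{Corollary} \label{C:B}
A prosoluble group is the Galois group of an extension of $F$ having
finite local degree at every place if and only if it is countably
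based and has dense torsion.
\end{Corollary}

Neukirch's theorem also allows finitely many completions to be
prescribed. Wang's counterexample shows that some restriction is
needed for even exponent, and we prove the following (see Section
\ref{S:torsion}).

\begin{Theorem} \label{T:C}
Let $G$ be a countably based prosoluble torsion group, for example one
of finite exponent. For each $v$ in a finite set $\Sigma$ of places of
$F$, let $\phi_v$ be a homomorphism from the absolute Galois group of
$F_v$ to $G$. Assume that $\phi_v$ is trivial whenever $v$ is finite
and its residue characteristic divides the order of $G$. Then there is
a surjection from the absolute Galois group of $F$ onto $G$ whose
restriction at each $v \in \Sigma$ is conjugate to $\phi_v$.
\end{Theorem}

Theorem \ref{T:C} has a short proof, because a profinite torsion group
is locally finite by a theorem of Zelmanov. That proof gives no
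control over the decomposition groups outside $\Sigma$. Nor does it
apply to any infinite, finitely generated pro-$p$ group, since such a
group has no dense, locally finite subgroup. Theorem \ref{T:A}
requires a different argument, which we shall now sketch.

We ascend a chief series of $G$. At a finite quotient $H$ we keep a
surjection $\phi: \Omega_F \to H$ from the absolute Galois group of
$F$. At each ramified place $v$ we keep a lift of $\phi|_{\Omega_v}$
to $G$ that factors through a finite cyclic group $C_v$; this is a
version of the classical Scholz condition. We also keep one piece of
global information, namely a lift $\sigma$ of $\phi$ to an extension
of $H$ by an abelian group whose exponent depends only upon $F$.

Chief factors of $l$-power order with $\mu_l \not\subseteq F$ are
treated by Neukirch's method. For the others we use Demeio's theorem
\cite{De} that the Brauer--Manin obstruction is the only one for
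embedding problems with finite soluble kernel. That theorem controls
only finitely many places, and it introduces new ramified places about
which it says nothing. We therefore apply it to a very large finite
quotient of the free product $\Phi$ of the groups $C_v$ with a free
group. There are then two things to prove. The first is that the
single abelian lift $\sigma$ kills the Brauer--Manin obstruction for
\textit{all} finite quotients of $\Phi$ (Theorem \ref{T:lift}). The
second is that, if the quotient is large enough, then the Scholz
condition holds automatically at the new ramified places, because
$\Phi$ has very few metacyclic subgroups (Proposition
\ref{P:types}). The same solution also supplies the next $\sigma$, and
so the induction can continue.

We point out that \cite{De}, on which both Theorem \ref{T:A} and
Theorem \ref{T:C} depend, is at present a preprint. We also note that,
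for finitely generated pro-$p$ groups with $\mu_p \not\subseteq F$,
the results of \cite{HLMR} cover groups that do not have dense
torsion. Our method does not reach these, since it does not allow us
to choose the inertia generators at the new ramified places.

The paper is arranged as follows. In Section \ref{S:bm} we recall
Demeio's theorem and prove two lemmas on Brauer classes. Section
\ref{S:good} introduces the data that are carried through the
induction, and Section \ref{S:free} deals with free products. The
Brauer--Manin calculation is made in Section \ref{S:lift}. Sections
\ref{S:step1} and \ref{S:step2} contain the two cases of the inductive
step, from which Theorem \ref{T:A} and Corollary \ref{C:B} are deduced
in Section \ref{S:proof}. Theorem \ref{T:C} is proved in Section
\ref{S:torsion}.
\medskip

\noindent{\bf Notation and conventions.}

The absolute Galois group of a field $k$ is denoted by $\Omega_k =
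\Gal(k^c/k)$. We write $\mu(k)$ for the group of roots of unity in
$k$, and we set $\mu = \mu(F^c)$ and $i = \sqrt{-1}$. For each place
$v$ of $F$ we fix a decomposition group $\Omega_v \subseteq
\Omega_F$. If $v$ is finite, then $q_v$ is the order of its residue
field and $\Fr_v \in \Omega_v$ is a Frobenius element.

Let $\Pi$ be the set of primes $p$ with $\mu_p \subseteq F$, and let
$w$ be the order of the $\Pi$-part of $\mu(F(i))$. Thus $4 \mid w$,
the prime divisors of $w$ are the elements of $\Pi$, and $\mu_w
\subseteq F(i)$.

Homomorphisms of profinite groups are continuous, and $\langle \cdots
\rangle$ denotes the closed subgroup generated by a set of
elements. We write $x_p$ for the $p$-component of an element $x$ of a
profinite group, and $C[w]$ for the $w$-torsion of an abelian group
$C$. A homomorphism on $\Omega_v$ is \textit{unramified} (respectively
\textit{tame}) if it is trivial on inertia (respectively on wild
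inertia).

Throughout, $G$ is a countably based prosoluble group with dense
torsion. If $H$ is a finite quotient of $G$, then $\pi_H: G \to H$
denotes the projection. Our hypothesis means that every element of $H$
is the image of an element of $G$ of finite order.


\section{Embedding problems and Brauer groups} \label{S:bm}

In this section we shall collect the facts about the Brauer--Manin
obstruction that are needed later.

Let $\phi: \Omega_F \to H$ be a homomorphism to a finite group, and
let $Q \to H$ be a surjection of finite groups with kernel $B$. Set $E
= \Omega_F \times_H Q$. If $k$ is an extension of $F$, then a lift $s:
\Omega_k \to Q$ of $\phi|_{\Omega_k}$ determines a homomorphism
$\Omega_k \to E$, which we also denote by $s$.

Embed $Q$ in $\SL_d(\bQ)$, and let $X$ be the twist of $\SL_d/B$ by
$\phi$. This is a homogeneous space of $\SL_d$ over $F$, with
geometric stabiliser $B$ and fundamental group $E$. We write
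$\Br_{nr}(X) \subseteq \Br(X)$ for the Brauer group of a smooth
compactification of $X$. The following facts are standard (see
\cite{PS}, \cite[\S3]{LA} and \cite{CTS}).

(X1) Each point of $X(k)$ determines a lift $s: \Omega_k \to Q$ up to
conjugation by $B$, and every lift arises in this way. If $k$ is a
local field, then the class of $s$ is locally constant on $X(k)$.

(X2) We have $\Br(X) = H^2(E, \mu)$, and the value of $b \in \Br(X)$
at a point giving rise to $s$ is $s^*b \in H^2(k, \mu) = \Br(k)$.

(X3) The group $\Br_{nr}(X)$ is finite modulo the image of
$\Br(F)$. If $b \in \Br_{nr}(X)$ and $K/F$ is finite, then $b$
vanishes on $X(K_u)$ for all but finitely many places $u$ of $K$.

Demeio has proved that if $B$ is soluble, then $X(F)$ is dense in the
subset of $\prod_v X(F_v)$ that is orthogonal to $\Br_{nr}(X)$ (see
\cite[Theorem 1.1]{De}; the supersoluble case is due to Harpaz and
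Wittenberg \cite{HW}). In view of (X1) and (X2), this gives the
following statement.

\begin{theorem}[Demeio] \label{T:dem}
Suppose that $B$ is soluble. For each place $v$ of $F$, let $s_v:
\Omega_v \to Q$ be a lift of $\phi|_{\Omega_v}$, and assume that
\begin{equation} \label{E:bm}
\sum_v \inv_v(s_v^*b) = 0 \quad \text{for all $b \in \Br_{nr}(X)$.}
\end{equation}
Then for every finite set $S$ of places there is a lift $\psi:
\Omega_F \to Q$ of $\phi$ such that $\psi|_{\Omega_v}$ is conjugate to
$s_v$ under $B$ for all $v \in S$. \qed
\end{theorem}

\begin{lemma} \label{L:hs}
Let $K/F$ be finite, and let $1 \to R \to \cE \to \Omega_K \to 1$ be
an exact sequence of profinite groups with $H^2(R, \mu) = 0$. There is
a functorial exact sequence
\[
\Br(K) \to H^2(\cE, \mu) \xrightarrow{\rho} H^1(K, \Hom(R, \mu)).
\]
If $M$ is a finite $\Omega_K$-module, $t: \cE \to M$ is a $1$-cocycle
and $y \in H^1(K, \Hom(M, \mu))$, then $\rho(t \cup y)$ is, up to
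sign, the image of $y$ under the map induced by $t|_R: R \to M$.
\end{lemma}

\begin{proof}
The sequence comes from the Hochschild--Serre spectral sequence, in
which $E_2^{0,2} = 0$. The last assertion is its compatibility with
the cup product $E_2^{0,1} \times E_2^{1,0} \to E_2^{1,1}$.
\end{proof}

\begin{lemma} \label{L:const}
Let $K/F$ be a finite extension with $i \in K$ and $\phi(\Omega_K) =
1$, and let $C$ be a cyclic subgroup of $B$. Then the restriction of
any $b \in \Br_{nr}(X)$ to the subgroup $\Omega_K \times C$ of $E$
lies in the image of $\Br(K)$.
\end{lemma}

\begin{proof}
Let $t: \Omega_K \times C \to C$ be the projection. By Lemma
\ref{L:hs}, the restriction of $b$ has the form $b_0 + t \cup y$, with
$b_0 \in \Br(K)$ and
\[
y \in H^1(K, \Hom(C, \mu)) \simeq K^{\times}/(K^{\times})^{|C|}.
\]
We see from (X1)--(X3) that, for almost all places $u$ of $K$, we have
$b_0 + \chi \cup y = 0$ in $\Br(K_u)$ for every $\chi \in H^1(K_u,
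C)$. Local duality now shows that $y$ is trivial at almost all $u$. As
$i \in K$, the special case of the Grunwald--Wang theorem does not
arise (see \cite[IX.1]{NSW}), and so $y = 0$.
\end{proof}


\section{Local data and good systems} \label{S:good}

Our aim in this section is to formulate the inductive hypothesis used
in the proof of Theorem \ref{T:A}.

\begin{lemma} \label{L:S0}
There is a finite set $S_0$ of places of $F$, containing all $v \mid
2\infty$, such that if $L/F$ is a finite Galois extension in which
every place of $S_0$ splits completely, then
\[
\mu(L) = \mu(F), \qquad \mu(L(i)) = \mu(F(i)).
\]
We may choose $S_0$ to avoid any given finite set of places $v \nmid
2\infty$.
\end{lemma}

\begin{proof}
Put into $S_0$ a finite place $v_0$ outside the given set. Then
$\mu(L(i)) \subseteq \mu_m$, where $m = |\mu(F_{v_0}(i))|$. For each
$K \in \{F, F(i)\}$ and each $\zeta \in \mu_m$ with $\zeta \notin K$,
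there are infinitely many places of $K$ that do not split completely
in $K(\zeta)$. Put into $S_0$ the place of $F$ below one of them,
again avoiding the given set. Then $\zeta \notin LK$.
\end{proof}

We fix such a set $S_0$ from now on.

\begin{definition} \label{D:datum}
A \textit{local datum} at a place $v$ of $F$ is a triple $(C_v,
\chi_v, j_v)$, consisting of a finite cyclic group $C_v$ and
homomorphisms
\[
\Omega_v \xrightarrow{\chi_v} C_v \xrightarrow{j_v} G,
\]
such that $w^2$ divides $|\Ker(j_v)|$, the character $\chi_v$ is tame,
and $\chi_v = 1$ if $v \mid 2\infty$. We do not require $\chi_v$ to be
surjective. \qed
\end{definition}

For each finite quotient $H$ of $G$, choose a presentation $H =
\mathcal{F}/\mathcal{R}$ with $\mathcal{F}$ free of finite rank, and
set
\[
\wt{H} := \mathcal{F}/[\mathcal{R}, \mathcal{R}]\mathcal{R}^w.
\]
This is a finite soluble group. If $H_1 \to H$ is any surjection of
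finite groups whose kernel is abelian and killed by $w$, then there is
a homomorphism $\wt{H} \to H_1$ over $H$.

\begin{lemma} \label{L:cyc}
Let $(C_v, \chi_v, j_v)$ be a local datum, and let $H_1 \to H$ be as
above. Then $\pi_H j_v$ lifts to a homomorphism $C_v \to H_1$, and
every such lift is trivial on $C_v[w]$.
\end{lemma}

\begin{proof}
Let $c$ generate $C_v$, and let $a$ be the order of $\pi_H
j_v(c)$. Then $aw^2$ divides $|C_v|$. Every preimage of $\pi_H j_v(c)$
in $H_1$ is killed by $aw$, and hence by $|C_v|/w$.
\end{proof}

\begin{lemma} \label{L:local}
Suppose that $v \nmid 2\infty$. Let $\chi$ be a character of
$\Omega_v$ of finite order, and let $k/F_v$ be the extension cut out
by $\chi^w$. Then the inflation map
\[
H^2(\Gal(k(i)/F_v), \mu_w) \to H^2(F_v, \mu_w)
\]
is zero.
\end{lemma}

\begin{proof}
Suppose first that $i \in F_v$, so that $\mu_w \subseteq F_v$. Regard
characters as taking values in $\bQ/\bZ$, and let $\delta$ be the
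coboundary map to $H^2(-, \bZ)$. Every class on the left has the form
$\zeta \cup \delta(\chi^w)$ with $\zeta \in \mu_w$, and this inflates
to $w(\zeta \cup \delta\chi) = 0$.

Suppose next that $i \notin F_v$. Applying the same argument over
$F_v(i)$, we see that it suffices to consider $2$-primary classes. As
$q_v \equiv 3 \pmod 4$, the $2$-part of the unit group of $F_v$ has
order $2$, and so $k(i)/F_v$ is an abelian extension of odd
ramification index. Every $2$-primary class is inflated from its
maximal $2$-subextension, which is unramified. The result follows,
because $\widehat{\bZ}$ has cohomological dimension one.
\end{proof}

\begin{definition} \label{D:good}
A \textit{good system} for a finite quotient $H$ of $G$ consists of a
homomorphism $\phi: \Omega_F \to H$, a lift $\sigma: \Omega_F \to
\wt{H}$ of $\phi$, a finite set $S \supseteq S_0$ of places, and a
local datum $(C_v, \chi_v, j_v)$ at each $v \in S$, such that:

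(G1) $\phi|_{\Omega_v} = \pi_H j_v \chi_v$ for all $v \in S$, and
$\chi_v = 1$ for all $v \in S_0$;

(G2) $\sigma$ is unramified outside $S$, and is trivial on
$\Ker(\chi_v^w)$ for all $v \in S$.

We denote such a system by $(\phi, \sigma, S)$. Let $H'$ be a finite
quotient of $G$ through which $\pi_H$ factors. A good system $(\phi',
\sigma', S')$ for $H'$ \textit{extends} $(\phi, \sigma, S)$ if $\phi'$
lifts $\phi$, if $S' \supseteq S$, and if at each $v \in S$ the two
local data agree up to conjugation of $j_v$ by an element of $G$. No
relation between $\sigma$ and $\sigma'$ is required. \qed
\end{definition}

Observe that every place of $S_0$ splits completely in the fields cut
out by $\phi$ and by $\sigma$, so that Lemma \ref{L:S0} applies to
these fields.

\begin{lemma} \label{L:enlarge}
Let $(\phi, \sigma, S)$ be a good system for $H$. Suppose that $v
\notin S$, and that $g \in G$ has finite order and satisfies $\pi_H(g)
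= \phi(\Fr_v)$. Then there is a local datum at $v$, with $\chi_v$
unramified and $j_v\chi_v(\Fr_v) = g$, for which $(\phi, \sigma, S
\cup \{v\})$ is a good system.
\end{lemma}

\begin{proof}
Let $C_v = \langle c \rangle$ have order $w^2|g|$, and set
$\chi_v(\Fr_v) = c$ and $j_v(c) = g$. Then $\chi_v^w$ is unramified of
order $w|g|$, and this integer kills $\sigma(\Fr_v)$.
\end{proof}


\section{Free products of cyclic groups} \label{S:free}

In this section $\Phi$ denotes the free prosoluble product of finitely
many finite cyclic groups $C_u$ $(u \in S)$ and a free prosoluble
group $\Phi_0$ of finite rank. We shall show that tame local
homomorphisms to large finite quotients of $\Phi$ are of a very
restricted shape.

\begin{lemma} \label{L:free}
(a) Every open subgroup $R$ of $\Phi$ is a free prosoluble product of
finitely many procyclic groups, and $H^2(R, \bQ/\bZ) = 0$.

(b) Every element of finite order in $\Phi$ is conjugate to an element
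of some $C_u$. The normaliser of a non-trivial subgroup of
$hC_uh^{-1}$ is $hC_uh^{-1}$.

(c) The group $\Phi$ has an open subgroup all of whose pro-$p$
subgroups are free, for every prime $p$.
\end{lemma}

\begin{proof}
The first assertion of (a) is the Kurosh subgroup theorem
\cite[Theorem 9.1.9]{RZ}. Procyclic groups have trivial Schur
multiplier, so any class in $H^2(R, \bQ/\bZ)$ is represented by a
central extension of $R$ by a finite cyclic group that splits over
each free factor. This extension is prosoluble, and therefore it
splits.

Part (b) is due to Herfort and Ribes (see \cite{HR}, \cite[Theorem
9.1.12]{RZ} and \cite[\S7.1]{Ri}). For (c), the Kurosh theorem shows
that the kernel of $\Phi \to \prod_u C_u$ is free prosoluble, and
hence projective.
\end{proof}

\begin{proposition} \label{P:types}
Let $\theta: \Phi \to D$ be a homomorphism to a finite group that is
trivial on each $C_u[2]$. Let $R$ be an open normal subgroup of $\Phi$
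such that $\theta(R)$ is a $\Pi$-group, and let $N$ be a multiple of
the exponent of $D$. Then $\Phi$ has an open normal subgroup $U
\subseteq R \cap \Ker(\theta)$ with the following property.

Suppose that $v \nmid w$ is a finite place of $F$, and that $\psi:
\Omega_v \to \Phi/U$ is tame and maps inertia into $R/U$. Then at
least one of the following holds:

(I) $\theta\psi(\omega) = \theta(h\chi(\omega)h^{-1})$ for all $\omega
\in \Omega_v$, where $h \in \Phi$, $u \in S$, and $\chi: \Omega_v \to
C_u$ is a tame character;

(II) $\theta\psi = \lambda\chi$, where $\chi: \Omega_v \to \bZ/N\bZ$
is a tame character and $\lambda: \bZ/N\bZ \to D$ is a homomorphism.
\end{proposition}

\begin{proof}
We first choose $U$. Set $\mathcal{Q} = \prod_{p \in \Pi}(1 +
p\bZ_p)$, and let $N'$ be the $\Pi$-part of $N\prod_u |C_u|$. Let $Y$
be the set of triples $(t, f, q) \in R \times \Phi \times \mathcal{Q}$
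such that $\langle t \rangle$ is a pro-$\Pi$ group and $ftf^{-1} =
t^q$. For each open normal subgroup $U \subseteq R \cap \Ker(\theta)$
of $\Phi$, define $Y_U \subseteq R/U \times \Phi/U \times \mathcal{Q}$
by the same conditions. The spaces $Y_U$ are compact, and $Y =
\varprojlim Y_U$. The rule
\[
(t, f, q) \mapsto (\theta(t), \theta(f), q \bmod N')
\]
gives compatible continuous maps from these spaces to a finite set. By
compactness, we may choose $U$ so that $Y_U$ and $Y$ have the same
image.

Now let $v$ and $\psi$ be given. Let $\tau$ be the $\Pi$-component of
a generator of tame inertia at $v$, so that $\Fr_v \tau \Fr_v^{-1} =
\tau^{q_v}$. Since $\theta(R)$ is a $\Pi$-group, $\theta\psi$ factors
through the quotient $\langle \tau \rangle \rtimes \widehat{\bZ}$ of
$\Omega_v$. A homomorphism from this quotient to a finite abelian
group is given by choosing any image for $\Fr_v$, together with any
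image for $\tau$ that is a $\Pi$-element killed by $q_v - 1$. As
$\mu_p \subseteq F$ for $p \in \Pi$, we have $q_v \in \mathcal{Q}$,
and so $(\psi(\tau), \psi(\Fr_v), q_v) \in Y_U$. Hence there is $(t,
f, q) \in Y$ with
\[
\theta(t) = \theta\psi(\tau), \quad \theta(f) = \theta\psi(\Fr_v),
\quad q \equiv q_v \pmod{N'}.
\]

Suppose that some $t_p$ is non-trivial and of finite order. Both $t$
and $f$ normalise $\langle t_p \rangle$, so Lemma \ref{L:free}(b)
shows that they lie in a single conjugate $hC_uh^{-1}$. It follows
that $t^q = t$, whence $t^{q_v} = t$. We may therefore define $\chi$
by $\chi(\tau) = h^{-1}th$ and $\chi(\Fr_v) = h^{-1}fh$, and then (I)
holds.

Suppose instead that each $t_p$ is trivial or of infinite order. Write
$q = (q(p))_{p \in \Pi}$. Since $q(p)$ lies in the pro-$p$ group $1 +
p\bZ_p$, the pro-$p$ groups $P_p := \langle t_p, f_p \rangle$ commute
with one another as $p$ runs over all primes. Let $N_p$ be the
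$p$-part of $N$. To prove (II), it suffices to find for each $p$ a
tame character $\chi_p: \Omega_v \to \bZ/N_p\bZ$ and a homomorphism
$\lambda_p: \bZ/N_p\bZ \to \theta(P_p)$ such that $\chi_p$ factors
through $\langle \tau \rangle \rtimes \widehat{\bZ}$ and
\[
\lambda_p\chi_p(\tau) = \theta(t_p), \qquad
\lambda_p\chi_p(\Fr_v) = \theta(f_p).
\]
If $t_p = 1$, we take $\chi_p$ to be unramified, with $\chi_p(\Fr_v) =
1 \bmod N_p$, and we set $\lambda_p(1) = \theta(f_p)$.

Assume then that $t_p$ has infinite order, so that $p \in \Pi$. The
group $P_p$ is metacyclic, and it is virtually free by Lemma
\ref{L:free}(c), so $\langle t_p \rangle$ is open in $P_p$. The
centraliser $Z$ of $t_p$ in $P_p$ is abelian, because $Z/\langle t_p
\rangle$ is cyclic, and it is torsion-free by Lemma
\ref{L:free}(b). Thus $Z \simeq \bZ_p$. Moreover $q(p)$ has finite
order, and so either $q(p) = 1$, or $p = 2$ and $q(2) = -1$.

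If $q(p) = 1$, then $P_p = Z \simeq \bZ_p$ and $q_v \equiv 1
\pmod{N_p}$. We let $\chi_p$ send $\tau$ and $\Fr_v$ to the images of
$t_p$ and $f_p$ in $\bZ_p/N_p\bZ_p$, and we let $\lambda_p$ be the map
induced by $\theta$.

If $p = 2$ and $q(2) = -1$, then $f_2$ acts on $Z$ by inversion and
fixes $f_2^2 \in Z$. Hence $f_2$ and $t_2f_2$ are involutions. Lemma
\ref{L:free}(b) and our hypothesis on $\theta$ imply that $\theta(P_2)
= 1$, and so we may take $\chi_2$ and $\lambda_2$ to be trivial.
\end{proof}


\section{A lifting theorem} \label{S:lift}

We shall now explain the role of the homomorphism $\sigma$ in
Definition \ref{D:good}.

\begin{theorem} \label{T:lift}
Let $(\phi, \sigma, S)$ be a good system for $H$. Let $\Phi$ be the
free prosoluble product of the groups $C_v$ $(v \in S)$ and a free
prosoluble group of finite rank. Let $\Phi \to H$ be a surjection,
with kernel $R$, that restricts to $\pi_H j_v$ on each $C_v$.

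Suppose that $U \subseteq R$ is an open normal subgroup of $\Phi$, and
that $T$ is a finite set of places disjoint from $S$. Then $\phi$ has
a lift $\psi: \Omega_F \to \Phi/U$ that is unramified at all places of
$T$, and whose restriction to $\Omega_v$ is conjugate under $R$ to
$\chi_v \bmod U$ for every $v \in S$.
\end{theorem}

\begin{proof}
Define lifts $s_v: \Omega_v \to \Phi$ of $\phi|_{\Omega_v}$ by taking
$s_v = \chi_v$ for $v \in S$, and any unramified lift for $v \notin
S$. Let $X$ be the homogeneous space attached to $\phi$ and $\Phi/U
\to H$. By Theorem \ref{T:dem}, it suffices to verify \eqref{E:bm} for
the lifts $s_v \bmod U$.

Let $b \in \Br_{nr}(X)$, and use the same letter for its inflation to
$\cE := \Omega_F \times_H \Phi$. Lemma \ref{L:free}(a) allows us to
apply Lemma \ref{L:hs} to $\cE$, and we set
\[
y := \rho(b) \in H^1(F, \Hom(R, \mu)).
\]
Let $L$ be the field cut out by $\phi$, and set $K = L(i)$. Write $M =
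R/R_1$ for the largest abelian quotient of $R$ killed by $w$. This is
a finite $H$-module, and so it is an $\Omega_F$-module via $\phi$. We
proceed in three steps.
\smallskip

I. We claim that $y$ is the image of a class
\[
y_0 \in H^1(\Gal(K/F), \Hom(M, \mu_w)).
\]
Express $R$ as a free product of procyclic groups $Z_1, \ldots,
Z_r$. Then $\Hom(R, \mu) = \bigoplus_k \Hom(Z_k, \mu)$ as
$\Omega_K$-modules. By functoriality, the $k$-th component of
$y|_{\Omega_K}$ is obtained by applying $\rho$ to the restriction of
$b$ to $\Omega_K \times Z_k$. Lemma \ref{L:const}, applied to the
image of $Z_k$ in $R/U$, shows that this component is zero. Hence
$y|_{\Omega_K} = 0$.

Consider the $p$-primary part of $y$. If $p \notin \Pi$, then $p$ is
odd, so this part is already trivial over $L$. Since $\mu_p
\not\subseteq L$ by Lemma \ref{L:S0}, the group $\Omega_L$ has no
non-zero fixed points on $\Hom(R, \mu_{p^{\infty}})$, and the
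inflation-restriction sequence shows that this part is zero. On the
other hand, Lemma \ref{L:S0} shows that the $\Pi$-part of $\Hom(R,
\mu)^{\Omega_K}$ is $\Hom(R, \mu_w) = \Hom(M, \mu_w)$. The claim now
follows from the inflation-restriction sequence for $K/F$.
\smallskip

II. Composing $\sigma$ with a homomorphism $\wt{H} \to \Phi/R_1$ over
$H$, we obtain a lift $\sigma_1: \Omega_F \to \Phi/R_1$ of $\phi$ that
satisfies (G2). The map
\[
t: \cE \to M; \quad (\omega, x) \mapsto (x \bmod R_1) \cdot
\sigma_1(\omega)^{-1}
\]
is a $1$-cocycle whose restriction to $R$ is the projection onto
$M$. By Lemma \ref{L:hs}, we have $b = b_0 \pm t \cup y_0$ for some
$b_0 \in \Br(F)$. The local invariants of $b_0$ sum to zero, and so it
is enough to show that
\begin{equation} \label{E:term}
s_v^*t \cup y_0 = 0 \quad \text{in $H^2(F_v, \mu_w)$}
\end{equation}
for every place $v$.
\smallskip

III. If $v \notin S$, then $s_v$, $\sigma_1$ and $K/F$ are all
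unramified at $v$. The class in \eqref{E:term} is therefore inflated
from $H^2(\widehat{\bZ}, \mu_w) = 0$.

Suppose that $v \in S$. Both $\sigma_1|_{\Omega_v}$ and $s_v \bmod
R_1$ are trivial on $\Ker(\chi_v^w)$, the former by (G2) and the
latter by Lemma \ref{L:cyc}. If $v \mid 2\infty$, then $\chi_v = 1$,
and so $s_v^*t$ is trivial. Otherwise, let $k/F_v$ be the extension
cut out by $\chi_v^w$. Then $\phi$ is trivial on $\Omega_k$, so both
$s_v^*t$ and $y_0|_{\Omega_v}$ are inflated from
$\Gal(k(i)/F_v)$. Hence \eqref{E:term} follows from Lemma
\ref{L:local}.
\end{proof}


\section{The inductive step I} \label{S:step1}

In this section and the next, we fix an exact sequence
\[
1 \to A \to H' \to H \to 1
\]
in which $H'$ and $H$ are finite quotients of $G$ and $A$ is a minimal
normal subgroup of $H'$. Thus $A$ is an elementary abelian $l$-group
for some prime $l$. We begin with the case in which $\mu_l \subseteq
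F$.

\begin{proposition} \label{P:step1}
If $l \in \Pi$, then every good system $(\phi, \sigma, S)$ for $H$
extends to a good system for $H'$.
\end{proposition}

\begin{proof}
Choose a free prosoluble group $\Phi_0$ of finite rank and a
homomorphism $\Phi_0 \to G$ whose composite with $\pi_{H'}$ is
surjective. Let $\Phi$ be the free prosoluble product of $\Phi_0$ and
the groups $C_u$ $(u \in S)$. Together with the maps $j_u$, our choice
gives a homomorphism $j: \Phi \to G$, and we set $R = \Ker(\pi_H j)$.

By Lemma \ref{L:cyc}, we may lift $\pi_{H'}j$ to a homomorphism
$\theta: \Phi \to \wt{H'}$, and $\theta$ is trivial on each
$C_u[w]$. The group $\theta(R)$ lies in the kernel of $\wt{H'} \to H$,
which is a $\Pi$-group because $l \in \Pi$. For each $x \in H'$,
choose a preimage $g_x \in G$ of finite order, and set $N =
w^2\prod_x |g_x|$. This is a multiple of the exponent of
$\wt{H'}$. Let $U$ be the subgroup afforded by Proposition
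\ref{P:types}.

Apply Theorem \ref{T:lift}, taking $T$ to be the set of places outside
$S$ that divide $w[\Phi:U]$. We obtain $\psi: \Omega_F \to
\Phi/U$. Set $\sigma' = \theta\psi$, and let $\phi'$ be its projection
to $H'$, which is a lift of $\phi$. Let $S'$ be the union of $S$ and
the set of places at which $\psi$ ramifies. It remains to give local
data at the places of $S'$ that satisfy (G1) and (G2).

If $v \in S$, then $\psi|_{\Omega_v} = r\chi_v r^{-1} \bmod U$ for
some $r \in R$. We take the datum $(C_v, \chi_v, j(r)j_v j(r)^{-1})$.

If $v \in S' \setminus S$, then $v \notin T$, so $v \nmid w$ and
$\psi$ is tame at $v$. As $\phi$ is unramified at $v$, inertia is
mapped into $R/U$, and so Proposition \ref{P:types} applies. In case
(I) we take the datum $(C_u, \chi, j(h)j_u j(h)^{-1})$. In case (II),
let $x \in H'$ be the image of $\lambda(1)$, and take the datum
$(\bZ/N\bZ, \chi, j_v)$ with $j_v(1) = g_x$. Here $|\Ker(j_v)| =
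N/|g_x|$ is divisible by $w^2$.

In each of these three cases, the new datum $(C_v, \chi_v, j_v)$ is
such that $\sigma'|_{\Omega_v}$ is the composite of $\chi_v$ with a
lift $C_v \to \wt{H'}$ of $\pi_{H'}j_v$. This gives (G1), and Lemma
\ref{L:cyc} shows that it also gives (G2).
\end{proof}


\section{The inductive step II} \label{S:step2}

When $\mu_l \not\subseteq F$, we shall follow Neukirch's method; the
only new point is that (G2) has to be preserved. We need the following
result, which is \cite[Theorem 1]{Neu}.

\begin{theorem}[Neukirch] \label{T:neu}
Let $A$ be a finite simple $\Omega_F$-module killed by $l$. Let $K
\subseteq K'$ be finite Galois extensions of $F$ such that $\Omega_K$
acts trivially on $A$, such that $\mu_l \not\subseteq K$, and such
that $K'/K$ is abelian. Let a class $z_v \in H^1(F_v, A)$ be given for
each $v$ in a finite set $S_1$ of places. Then there is $z \in H^1(F,
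A)$ that restricts to $z_v$ for all $v \in S_1$, and that has the
following property at each $v \notin S_1$: its restriction is split by
a cyclic extension of $F_v$, and is unramified unless $v$ splits
completely in $K'$. \qed
\end{theorem}

\begin{proposition} \label{P:step2}
If $l \notin \Pi$, then every good system $(\phi, \sigma, S)$ for $H$
with $\phi$ surjective extends to a good system for $H'$.
\end{proposition}

\begin{proof}
Let $K$ be the field cut out by $\sigma$. Then $\mu_l \not\subseteq K$
by Lemma \ref{L:S0}, and $A$ is a simple $\Omega_F$-module via
$\phi$. Define local lifts $s_v: \Omega_v \to H'$ of $\phi$ by taking
$s_v = \pi_{H'}j_v\chi_v$ for $v \in S$, and any unramified lift for
$v \notin S$.

We first observe that $\phi$ has a global lift $\psi: \Omega_F \to
H'$. The obstruction to this is a locally trivial class in $H^2(F,
A)$, so by Poitou--Tate duality it is enough to show that every
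locally trivial class in $H^1(F, \Hom(A, \mu_l))$ is zero. By the
Chebotarev density theorem, such a class is inflated from
$\Gal(K(\mu_l)/F)$. The normal subgroup $\Gal(K(\mu_l)/K)$ has order
prime to $l$ and no non-zero fixed points on $\Hom(A, \mu_l)$, and so
the class is indeed zero.

Each $a \in A$ has a preimage $g_a \in G$ of finite order, and on
replacing $g_a$ by its $l$-component, we may assume that this order is
a power of $l$. Let $N$ be the largest of these orders. Let $K'$ be
the compositum of $K(\mu_N)$ with the field cut out by $\psi$; this is
abelian over $K$. Let $S_1$ consist of $S$, the places above $l$, and
the places at which $\psi$ ramifies. Apply Theorem \ref{T:neu} to the
classes of the cocycles $\omega \mapsto s_v(\omega)\psi(\omega)^{-1}$
for $v \in S_1$, and let $z$ be a cocycle representing the resulting
class. Then
\[
\phi'(\omega) := z(\omega)\psi(\omega)
\]
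defines a lift of $\phi$ whose restriction at each $v \in S_1$ is
conjugate to $s_v$ under $A$. Let $S'$ be the union of $S$ and the set
of places at which $\phi'$ ramifies. After conjugating the maps $j_v$,
we may assume that (G1) holds for $\phi'$ at all $v \in S$.

Suppose that $v \in S' \setminus S$. Then $v \notin S_1$ and $z$ is
ramified at $v$, so $v$ splits completely in $K'$. Hence $\psi$ and
$\sigma$ are trivial on $\Omega_v$, and $\phi'|_{\Omega_v} =
z|_{\Omega_v}$ is a homomorphism onto a cyclic subgroup $\langle a
\rangle$ of $A$. As $\mu_N \subseteq F_v$, Kummer theory shows that it
lifts to a character $\chi_v: \Omega_v \to \langle g_a \rangle$, which
is tame because $v \nmid l$. We take $C_v$ to be the cyclic group
$\langle g_a \rangle \times \bZ/w^2\bZ$, with $j_v$ the projection onto
the first factor. Then (G1) holds at $v$, and $\Ker(\chi_v^w) =
\Ker(\chi_v)$.

We see that the homomorphism $(\phi', \sigma): \Omega_F \to H'
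\times_H \wt{H}$ is unramified outside $S'$, and is trivial on
$\Ker(\chi_v^w)$ for every $v \in S'$. To construct $\sigma'$, it
therefore suffices to find a homomorphism $H' \times_H \wt{H} \to
\wt{H'}$ over $H'$. Let $B$ be the kernel of $\wt{H'} \to H'$. As
$|B|$ is prime to $|A|$, the inflation map $H^2(H, B^A) \to H^2(H',
B)$ is an isomorphism. Every class in $H^2(H, B^A)$ becomes trivial on
$\wt{H}$, because $B^A$ is killed by $w$. Hence the pullback of the
extension $\wt{H'} \to H'$ to $H' \times_H \wt{H}$ splits, which gives
the required homomorphism.
\end{proof}


\section{Proof of Theorem \ref{T:A}} \label{S:proof}

We can now prove the following result, which is slightly more general
than Theorem \ref{T:A}.

\begin{theorem} \label{T:main}
Let $\Sigma$ be a finite set of places of $F$, and let a local datum
$(C_v, \chi_v, j_v)$ be given at each $v \in \Sigma$. Then there exist
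local data at all the remaining places, and a surjection $\phi:
\Omega_F \to G$, such that $\phi|_{\Omega_v}$ is conjugate to
$j_v\chi_v$ for every place $v$ of $F$.
\end{theorem}

\begin{proof}
Choose open normal subgroups $G = V_0 \supseteq V_1 \supseteq \cdots$
of $G$ with trivial intersection, such that each $V_n/V_{n+1}$ is
either trivial or a minimal normal subgroup of $G/V_{n+1}$. Set $G_n =
G/V_n$. List the places of $F$ as $v_0, v_1, \ldots$.

Choose the set $S_0$ of Lemma \ref{L:S0} so that it contains no $v \in
\Sigma$ with $v \nmid 2\infty$. At each $v \in S_0 \setminus \Sigma$,
take the datum $(\bZ/w^2\bZ, 1, 1)$. The trivial homomorphisms then
give a good system for $G_0 = 1$, with set of places $S_0 \cup
\Sigma$.

Suppose that we have a good system for $G_n$ whose homomorphism
$\phi_n$ is surjective. Since $G$ has dense torsion, Lemma
\ref{L:enlarge} allows us to assume that its set of places contains
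$v_n$. If $V_n = V_{n+1}$, there is nothing more to do. Otherwise, set
$A = V_n/V_{n+1}$, and choose $g \in V_n \setminus V_{n+1}$ of finite
order. Use Lemma \ref{L:enlarge} to adjoin a further place $v$ with
$\phi_n(\Fr_v) = 1$ and $j_v\chi_v(\Fr_v) = g$. By Proposition
\ref{P:step1} or Proposition \ref{P:step2}, the resulting system
extends to a good system for $G_{n+1}$, with homomorphism
$\phi_{n+1}$. The image of $\phi_{n+1}$ maps onto $G_n$ and meets $A$
non-trivially. This intersection is normal in $G_{n+1}$, because $A$
is abelian, and so it is equal to $A$. Hence $\phi_{n+1}$ is
surjective.

Set $\phi = \varprojlim \phi_n$; this is a surjection onto $G$. Each
place $v$ receives a local datum $(C_v, \chi_v, j_v)$ at some stage,
and thereafter this changes only by conjugation of $j_v$. Thus
$\phi|_{\Omega_v}$ and $j_v\chi_v$ are conjugate modulo $V_n$ for
every $n$, and so by compactness they are conjugate in $G$.
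\end{proof}

Each $j_v\chi_v$ is tame and has finite cyclic image. Theorem
\ref{T:A} therefore follows on taking, for $v \in \Sigma$, a cyclic
group $C_v = \langle c \rangle$ of order $w^2|g_v|$ with $j_v(c) =
g_v$, and letting $\chi_v$ be trivial if $v \mid 2\infty$, and
unramified with $\chi_v(\Fr_v) = c$ otherwise.

\begin{proof}[Proof of Corollary \ref{C:B}]
Sufficiency follows from Theorem \ref{T:A}. Conversely, let $\Gamma$
be the Galois group of an extension of $F$ with finite local
degrees. It is countably based because $F^c$ is countable. By the
Chebotarev density theorem, every element of every finite quotient of
$\Gamma$ lies in the image of some decomposition group. These groups
are finite, and so $\Gamma$ has dense torsion.
\end{proof}


\section{Torsion groups} \label{S:torsion}

In this final section we shall prove Theorem \ref{T:C}. Suppose that
$G$ is a torsion group. By Zelmanov's theorem \cite{Ze}, every finite
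subset of $G$ generates a finite subgroup. Let $V_n$ and $G_n$ be as
in the proof of Theorem \ref{T:main}. We shall construct homomorphisms
$\psi_n: \Omega_F \to G$ with finite image, such that:

(a) $\psi_n|_{\Omega_v}$ is conjugate to $\phi_v$ for each $v \in
\Sigma$;

(b) $\pi_{G_n}\psi_n$ is surjective, and $\psi_{n+1} \equiv \psi_n
\pmod{V_n}$.

The inverse limit of the maps $\pi_{G_n}\psi_n$ is then a surjection
onto $G$, and it has the required local behaviour by compactness.

Each $\Omega_v$ is topologically finitely generated, so the images of
the maps $\phi_v$ generate a finite subgroup $Q$ of $G$. Consider the
homogeneous space $X$ attached to $Q \to 1$. Lucchini Arteche has
shown that every class in $\Br_{nr}(X)$ is constant on $X(F_v)$ unless
$v$ is a finite place dividing $|Q|$ (see \cite[\S6]{LA}, and
cf. \cite[Corollary 1.2]{De}). Hence the family consisting of $\phi_v$
for $v \in \Sigma$ and of the trivial homomorphism for $v \notin
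\Sigma$ satisfies \eqref{E:bm}, and Theorem \ref{T:dem} yields
$\psi_0$.

Suppose that $\psi_n$ has been constructed. If $V_n = V_{n+1}$, we
take $\psi_{n+1} = \psi_n$. Otherwise, choose $g \in V_n \setminus
V_{n+1}$, and let $Q$ be the finite group generated by $g$ and the
image of $\psi_n$. Let $X$ be attached to $\pi_{G_n}\psi_n$ and $Q \to
G_n$. Since $\psi_n$ is a global lift, its restrictions satisfy
\eqref{E:bm}. By (X3) and the Chebotarev density theorem, there is a
finite place $v \notin \Sigma$ such that $\psi_n(\Omega_v) = 1$ and
every class in $\Br_{nr}(X)$ is constant on $X(F_v)$. Thus
\eqref{E:bm} continues to hold when we replace $\psi_n|_{\Omega_v}$ by
the unramified homomorphism sending $\Fr_v$ to $g$.

Theorem \ref{T:dem} now gives a lift $\psi_{n+1}: \Omega_F \to Q$ of
$\pi_{G_n}\psi_n$ that satisfies (a), and whose image contains a
conjugate of $g$. Exactly as in the proof of Theorem \ref{T:main}, it
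follows that $\pi_{G_{n+1}}\psi_{n+1}$ is surjective. This proves
Theorem \ref{T:C}. \qed


\end{document}
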